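\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\bbp{\mathbb P}
\def\bbh{\mathbb H}
\def\calg{\mathcal G}
\def\wt{\widetilde}

\begin{document}

\title{Singular Fibers and Symplectic Kodaira Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f:\,S\to\bbp^1$ be a nontrivial semi-stable Lefschetz fibration of genus $g\geq2$ with $s$ singular fibers, each of which may have many nodes. No complex structure on $S$ is assumed. If the symplectic Kodaira dimension $\kappa(S)$ is non-negative, then $s\geq6$. If $\kappa(S)>0$, then $s\geq7$. Both bounds are optimal. They follow from the inequality $K_f^2\leq(g-1)\big(s-2+2\lfloor\frac{s-2}{3}\rfloor\big)$, which also sharpens the canonical class inequality for algebraic surfaces.
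\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a closed oriented smooth $4$-manifold. A \emph{semi-stable Lefschetz fibration} is a smooth map $f:\,S\to\bbp^1$ with connected fibers such that $f=xy$ near each critical point, in complex coordinates compatible with the orientations, and no fiber contains a sphere of square $-1$. A fiber may contain any number of critical points. We write $g$ for the genus of a smooth fiber $F$ and $s$ for the number of singular fibers, and call $f$ nontrivial if $s>0$. For $g\geq2$, such fibrations correspond to relations $T_1\cdots T_s=1$ in the mapping class group in which every $T_i$ is a \emph{positive multitwist}, i.e., a nonempty product of right Dehn twists about disjoint essential curves.

When $f$ is holomorphic and nontrivial, the least possible $s$ has been studied since Beauville \cite{bea} showed that $s\geq4$. For $g\geq2$, Tan \cite{tan} obtained $s\geq5$, and Tan, Tu and Zamora \cite{ttz} obtained $s\geq6$ if $\kappa(S)\geq0$. Lu, Tan and Zuo \cite[Theorem 1.1]{ltz} proved that $s\geq7$ if $S$ is of general type. The case $\kappa(S)=1$, which they left open, was recently settled by Hu, L\"u and Zuo \cite{hlz}. These proofs rest on Hodge theory or on the Miyaoka--Yau inequality.

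The purpose of this note is to remove the complex structure. For $g\geq2$, the manifold $S$ is symplectic by a theorem of Gompf \cite[Theorem 10.2.18]{gs}. So it has a symplectic Kodaira dimension $\kappa(S)$, which is the usual one if $S$ is a projective surface \cite{li06,dz}.

\begin{theorem}\label{thm-main}
Let $f:\,S\to\bbp^1$ be a nontrivial semi-stable Lefschetz fibration of genus $g\geq2$ with $s$ singular fibers.
\begin{enumerate}
\item If $\kappa(S)=0$, then $s\geq6$.
\item If $\kappa(S)=1$ or $2$, then $s\geq7$.
\end{enumerate}
The bound is attained for each of the three values of $\kappa(S)$.
\end{theorem}

These fibrations form a much larger class than the algebraic ones. Every closed symplectic $4$-manifold has a blow-up carrying a Lefschetz fibration \cite{don}, and every finitely presented group occurs as $\pi_1(S)$ \cite{abkp}. Upper bounds for the number of critical points in terms of $s$ and $g$ are known in this setting \cite{abkp,bkp,bk}. We know of no earlier symplectic form of the bounds above.

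Let $K_S$ be the symplectic canonical class and $K_f=K_S+2F$ the relative one. The numerical part of \cite[Theorem 1.2]{ltz} extends as well.

\begin{theorem}\label{thm-six}
In the situation of Theorem \ref{thm-main}, suppose that $\kappa(S)\geq0$ and $s=6$. Then $K_f^2=6g-6$, and $S$ is the blow-up at exactly $2g-2$ points of a symplectic manifold with torsion canonical class. Each of the exceptional spheres has intersection number $1$ with $F$.
\end{theorem}

If such an $f$ is holomorphic, it is a Teichm\"uller family \cite{ltz}. We do not decide whether it is always isomorphic to a holomorphic fibration.

Both theorems come from the following inequality.

\begin{theorem}\label{thm-ineq}
For $f$ as in Theorem \ref{thm-main}, of any Kodaira dimension,
\begin{equation}\label{eq-main}
K_f^2\leq(g-1)\Big(s-2+2\Big\lfloor\frac{s-2}{3}\Big\rfloor\Big).
\end{equation}
Equality is attained by algebraic fibrations for $s=5,6,7$, and for every $s\geq5$ with $s\equiv2\pmod 3$.
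\end{theorem}

This gives new information for algebraic surfaces too. Tan's strict canonical class inequality \cite{tan} is $K_f^2<2(g-1)(s-2)$. For $s=6$, the arguments of \cite{ltz} give $K_f^2\leq6g-6$ when $p_g(S)>0$, and $K_f^2\leq6g-3$ otherwise. By \eqref{eq-main}, $K_f^2\leq s(g-1)$ whenever $s\leq7$.

To prove \eqref{eq-main}, we triangulate the base and attach a geodesic lamination of the fiber to each vertex. This produces a closed surface $\Sigma\subset S$ in the class $2K_f-(s-2)F$. Each component $\Sigma_0$, of degree $d$ over $\bbp^1$, satisfies
$$3K_f\cdot\Sigma_0=(s-4)d+\chi(\Sigma_0).$$
The inequality follows because $\chi(\Sigma_0)\leq2$ and $K_f\cdot\Sigma_0$ is an integer. The argument is in the spirit of the Milnor--Wood inequality. Branched multisections representing the relative canonical class were used by Hamenst\"adt \cite{ham} to study signatures of surface bundles, and the circle at infinity was applied to Lefschetz fibrations by Smith \cite{smi}.

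Section \ref{sec-lam} contains the results on laminations. We prove Theorem \ref{thm-ineq} in Section \ref{sec-ineq}, and deduce Theorems \ref{thm-main} and \ref{thm-six} in Section \ref{sec-kod}.

\section{Geodesic laminations}\label{sec-lam}

In this section, $F$ is a closed oriented hyperbolic surface of genus $g$, with universal cover $\bbh$. We attach a loop of singular line fields on $F$ to a triple of laminations, and compute its winding numbers.

\subsection{Preliminaries}
We recall some standard facts from \cite{cb} and \cite[Chapters 8 and 9]{thu}. By a \emph{lamination} we always mean a maximal geodesic lamination. Its complement in $F$ consists of
$$N=4g-4$$
open ideal triangles. Every geodesic multicurve is contained in a lamination. We identify a lamination with its lift to $\bbh$, and all choices in $\bbh$ are $\pi_1(F)$-equivariant. Leaves and triangles are determined by their points at infinity. So they make sense for every hyperbolic metric on $F$, and vary continuously with the metric.

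Two laminations are \emph{transverse} if they have no common leaf. In that case no leaf of the first shares an endpoint with a leaf of the second, since asymptotic leaves accumulate in $F$ on a common leaf. A lamination is \emph{minimal} if every half-leaf is dense in it, as a subset of $F$. There are uncountably many minimal laminations. Each of them is transverse to every other lamination.

We call two ideal triangles $\tau,\tau'\subset\bbh$ \emph{partners} if their six vertices alternate on the circle at infinity. Then $\tau\cap\tau'$ is a bounded open convex hexagon. Below, the word \emph{hexagon} refers to such an intersection. The first part of the next lemma is well known.

\begin{lemma}\label{lem-partner}
{\rm(1)} If $\Lambda,\Lambda'$ are transverse, every triangle of $\Lambda$ has exactly one partner among the triangles of $\Lambda'$.

{\rm(2)} If $\tau'$ and $\tau''$ are partners of $\tau$, then $\tau\cap\tau'\cap\tau''\neq\emptyset$.
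\end{lemma}

\begin{proof}
(1) Let $a$ be a vertex of a triangle $\tau$ of $\Lambda$. No leaf of $\Lambda'$ ends at $a$. Hence a ray to $a$ crosses leaves of $\Lambda'$ arbitrarily far out, and these leaves shrink to $a$. So some leaves of $\Lambda'$ separate $a$ from the other two vertices. They are nested, and since $\Lambda'$ is closed, one of them, $l_a$, is farthest from $a$. Every leaf of $\Lambda'$ meeting $\tau$ cuts off a vertex. Thus the part of $\tau$ between the three leaves $l_a$ misses $\Lambda'$, and these leaves bound a triangle of $\Lambda'$. It is a partner of $\tau$. Conversely, the sides of any partner are the leaves $l_a$.

(2) An arc cut off by a side of $\tau'$ contains one vertex of $\tau$, while an arc containing all the vertices of $\tau''$ contains at least two. So $\tau'$ meets $\tau''$. By Helly's theorem in the Klein model, it suffices to show that any three of the nine open half-planes defining the triangles meet. This is now clear unless there is one half-plane from each triangle.

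In that case the three complementary closed arcs do not cover the circle. Otherwise the two arcs coming from $\tau'$ and $\tau''$ would cover the closure of the complement of the third, which contains all three vertices of $\tau$. The half-planes meet near any uncovered point.
\end{proof}

\subsection{Line fields}\label{sec-fields}
A line field on $F$ is a unit section of the complex line bundle $TF^{\otimes2}$. Indices and winding numbers refer to this bundle, so a half-turn of a line has winding number $1$. An unoriented geodesic determines a tangent line at any $x\in\bbh$, by parallel transport from its point nearest to $x$. Hence an equivariant continuous family of geodesics $x\mapsto\ell(x)$ defines a line field, whether or not $\ell(x)$ passes through $x$.

For a vertex $a$ of an ideal triangle $\tau$, let $\Phi(\tau,a)$ be the set of geodesics joining $a$ to the opposite closed arc between the other two vertices. It is an interval whose ends are the two sides at $a$. We identify it with $[0,1]$, in the same way for all $(\tau,a)$.

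Let $\Lambda$ be a lamination. Choose a \emph{center} $p_\tau$ in each triangle $\tau$, and a number $r>0$. On each side of $\tau$, mark the two points at distance $r$ from the point of contact with the inscribed circle. The six segments from $p_\tau$ to these points cut $\tau$ into three compact triangles and three quadrilaterals $Q_a$, one for each ideal vertex $a$. Away from the centers, define $\ell(x)$ as follows.
\begin{itemize}
\item On $\Lambda$, it is the leaf through $x$.
\item On a compact triangle, it is the adjacent side of $\tau$.
\item On $Q_a$, it is the member of $\Phi(\tau,a)$ with parameter $d_0/(d_0+d_1)$. Here $d_0,d_1$ are the distances from $x$ to the two broken lines from $p_\tau$ to $a$ which bound $Q_a$, numbered like the corresponding sides.
\end{itemize}
This family is continuous. Indeed, suppose that points $x_j$ in distinct triangles converge to $x\in\Lambda$. Then $x_j$ lies deeper and deeper in a cusp $Q_a$ of its triangle, so all the members of the corresponding $\Phi(\tau,a)$ converge to the leaf through $x$. The same argument gives continuity when the metric and the centers vary.

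The resulting line field has the same index at all $N$ centers, since ideal triangles are congruent. As $2\chi(F)=-N$, this index is $-1$.

\begin{lemma}\label{lem-cross}
Let $\Lambda,\Lambda'$ be transverse, and suppose that the center of each triangle of either lamination lies in its partner. Let $\ell,\ell'$ be the associated families. If $r$ is large, then $\ell(x)$ crosses $\ell'(x)$ for every $x$ outside the hexagons. One value of $r$ suffices for a compact family of such data.
\end{lemma}

\begin{proof}
Let $A$ and $A'$ be the leaves or open triangles of $\Lambda$ and $\Lambda'$ containing $x$. Suppose that $A$ is a triangle. Since $A'$ is not its partner, $A'$ lies in one of the three closed half-planes complementary to the partner, say $P$. Exactly one vertex $a$ of $A$ lies at infinity in $P$.

The center of $A$ is outside $P$. For large $r$, so are the four marked points near the other two vertices. There are only finitely many such conditions modulo $\pi_1(F)$, and they are open. By convexity of $\bbh\setminus P$, we get $\ell(x)\in\Phi(A,a)$.

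No ideal point of $A'$ lies in the arc opposite to $a$. Since $A'$ meets $A$, it has ideal points on both sides of $a$. So the ideal points of $A$ and $A'$ form four alternating blocks. Every member of $\Phi(A,a)$, and in particular $\ell(x)$, joins the two arcs spanned by the blocks of $A$; such an arc may be a single point.

If $A$ is a leaf, there are again four blocks, and $\ell(x)=A$ joins those of $A$. The same statements hold for $A'$ and $\ell'(x)$. Thus the endpoints of $\ell(x)$ and $\ell'(x)$ alternate.
\end{proof}

In this situation we define a \emph{counterclockwise passage} from the first line field to the second. Outside the hexagons, rotate $\ell(x)$ counterclockwise about its crossing point with $\ell'(x)$, through an angle in $(0,\pi)$, until it reaches $\ell'(x)$. In a hexagon $H=\tau\cap\tau'$, move the singular point along the segment from $p_\tau$ to $p_{\tau'}$. The complement of its track in $\overline H\times[0,1]$ retracts onto the union of $\partial H\times[0,1]$ and the two punctured ends. So the homotopy extends over this complement. This can be done continuously for data depending on a parameter in an interval.

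A \emph{clockwise passage} is the reverse of a counterclockwise passage from the second field to the first.

\subsection{Triples of laminations}
Let $\Lambda_1,\Lambda_2,\Lambda_3$ be pairwise transverse, with indices modulo $3$. A triangle $\tau$ of $\Lambda_i$ has partners $\tau^{\pm}$ in $\Lambda_{i\pm1}$. We call the centers \emph{adapted} if $p_\tau\in\tau^-\cap\tau\cap\tau^+$ for all $\tau$, and any three mutual partners have the same center. Adapted centers exist by Lemma \ref{lem-partner}.

Fix adapted centers and passages $\Lambda_1\to\Lambda_2\to\Lambda_3\to\Lambda_1$, of which $k$ are clockwise. We obtain a loop of line fields. Its singular points trace out the union $\Gamma\subset F$ of the oriented segments $[p_\tau,p_{\tau^+}]$. For $x\in F\setminus\Gamma$, let $c(x)$ be the winding number of the loop at $x$. This is a locally constant function.

We call the triple \emph{positive} (resp.\ \emph{negative}) if every triangle is one of three mutual partners whose nine vertices, labeled by their laminations, occur counterclockwise in the order $123123123$ (resp.\ $132132132$). A general triple is neither.

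\begin{proposition}\label{prop-triple}
The set $\Gamma$ is a disjoint union of finitely many points and oriented simple closed curves. The curves form the boundary of a compact subsurface $W\subseteq F$ lying on their right, possibly $\emptyset$ or $F$, and
\begin{equation}\label{eq-c}
c=1-k+\mathbf 1_W\qquad\text{on }F\setminus\Gamma .
\end{equation}
For a positive triple $W=\emptyset$, and for a negative triple $W=F$.
\end{proposition}

\begin{proof}
\emph{Step 1: the set $\Gamma$.} In $\bbh$, the triangles form chains $\ldots,\tau^-,\tau,\tau^+,\ldots$, and $[p_\tau,p_{\tau^+}]$ lies in the hexagon $\tau\cap\tau^+$. Any two hexagons involve a common lamination. If they are distinct and meet, they therefore involve a common triangle, and are consecutive in a chain.

A closed chain of length $3$ thus gives an isolated point of $\Gamma$. Any other chain is infinite or has length at least $6$, so no point lies in three of its hexagons. Hence its centers are distinct, and each lies only on its two adjacent segments. Consecutive segments then meet only at their common end, and other pairs are disjoint. So the chain gives an embedded line or circle. The hexagons are locally finite, and the first assertion follows on passing to $F$.

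\emph{Step 2: points outside all hexagons.} At such a point $x$, the geodesics $\ell_1(x),\ell_2(x),\ell_3(x)$ cross pairwise. Move their endpoints, keeping the cyclic order, until all three pass through $x$. The three counterclockwise angles then add up to $\pi$ if the order is $123123$, and to $2\pi$ if it is $132132$. Each clockwise passage subtracts $\pi$. So $c(x)=1-k$ in the first case and $c(x)=2-k$ in the second.

\emph{Step 3: the function $c$.} A general point of a curve $\gamma\subset\Gamma$ is passed exactly once by a singular point, which has index $-1$. Hence $c$ is larger by $1$ on the right of $\gamma$ than on the left. The sign can be read off from the model $\overline{z-p(t)}$, with $p(t)$ running counterclockwise around a circle.

Take a segment $[p_\tau,p_{\tau^+}]$ of $\gamma$, with $\tau$ in $\Lambda_1$. Its ends lie in the distinct triangles $\tau^-$ and $\tau^{++}$ of $\Lambda_3$, so it crosses a leaf of $\Lambda_3$. Follow this leaf in either direction to the boundary of $\tau\cap\tau^+$. On the way we meet no other hexagon, hence no further point of $\Gamma$. We arrive at a point lying on two of the laminations, hence in no hexagon.

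By Step 2, the values of $c$ on both sides of $\gamma$ belong to $\{1-k,2-k\}$. So they are $1-k$ on the left and $2-k$ on the right. If there are curves, every component of $F\setminus\Gamma$ is adjacent to one, and \eqref{eq-c} follows. If there are none, $c$ is constant, and we apply Step 2 at a point of $\Lambda_1\cap\Lambda_2$.

\emph{Step 4: positive and negative triples.} Here there are no curves. Choose sides $l_1,l_2,l_3$ of three mutual partners whose endpoints have the order $123123$, resp.\ $132132$. We compute $c$ at $x=l_1\cap l_2$.

If $x$ lies in a triangle $A$ of $\Lambda_3$, the proof of Lemma \ref{lem-cross} gives $\ell_3(x)\in\Phi(A,a)\cap\Phi(A,a')$, where all members of the first set cross $l_1$ and all members of the second cross $l_2$. This intersection is connected and contains a side of $A$. So, whether or not $x\in\Lambda_3$, we can replace $\ell_3(x)$ by a leaf $l$ of $\Lambda_3$ without changing the cyclic order. Both $l$ and $l_3$ cross $l_1$ and $l_2$, and they do not cross each other. Hence they join the same pair of opposite quadrants. Step 2 now gives the result.
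\end{proof}

The next lemma will take care of the singular fibers.

\begin{lemma}\label{lem-twist}
Let $T$ be a positive multitwist, $\calg$ a minimal lamination, and $\Lambda$ a lamination with a closed leaf. For all large $n$, the triple $(\Lambda,T^n\calg,T^{n+1}\calg)$ is pairwise transverse, and it is positive or negative. The sign does not depend on $\Lambda$.
\end{lemma}

\begin{proof}
Let $C$ be the geodesic multicurve of $T$, and $\wt C\subset\bbh$ its preimage. Let $\tau$ be a triangle of $\calg$, with vertices $a_1,a_2,a_3$. Every half-leaf of $\calg$ crosses $C$ infinitely often, so the $a_j$ determine three distinct ends of the tree dual to $\wt C$. Their median is a component $U$ of $\bbh\setminus\wt C$. It has three boundary geodesics $C_j$, which cut off open arcs $I_j\ni a_j$ with disjoint closures.

Let $\wt T$ be the lift of $T$ fixing the ideal boundary of $U$. At infinity it acts as an earthquake along $\wt C$. Since all the twists have the same sign, it preserves each $I_j$ and moves every point of $I_j$ strictly in one direction around the circle. This direction depends neither on $j$ nor on $U$; see \cite{earth,smi}. Thus $\wt T^n\tau$ and $\wt T^{n+1}\tau$ are partners. In particular $T^n\calg\neq T^{n+1}\calg$, and transversality follows from minimality.

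Let $J_j^n\subset I_j$ be the arc from $\wt T^na_j$ to $\wt T^{n+1}a_j$. As $n\to\infty$, it shrinks to an endpoint of $C_j$. Let $\rho_n$ be the partner of $\wt T^n\tau$ in $\Lambda$. Suppose that $\rho_n$ has a vertex in $J_j^n$ for infinitely many $n$. Join it to the vertex of $\rho_n$ in the arc opposite to $\wt T^na_j$. The latter vertex stays in a fixed closed arc disjoint from $\overline{I_j}$. So these leaves of $\Lambda$ cross $C_j$, and a subsequence converges to a leaf sharing an endpoint with $C_j$. Since $C_j$ covers a closed geodesic, $C_j$ is then a leaf of $\Lambda$. This is impossible, because other leaves cross it.

Hence for large $n$ the vertices of $\rho_n$ avoid the three arcs $J_j^n$. The vertices of $\rho_n$, $\wt T^n\tau$, $\wt T^{n+1}\tau$ then have the order $123123123$ in the direction of motion. There are only $N$ triangles $\tau$ modulo $\pi_1(F)$, so the lemma follows.
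\end{proof}

\section{Canonical class inequality}\label{sec-ineq}

In this section we prove Theorem \ref{thm-ineq}. A multitwist determines its curves and exponents. So a positive multitwist is neither trivial nor the inverse of another one, and $s\geq3$.

Let $V$ be the vertical tangent bundle of $f$, viewed as a complex line bundle. It extends over the finitely many critical points, and $c_1(V)=-K_f$. We identify $H^2(S)$ with $H_2(S)$. The key step is the following.

\begin{proposition}\label{prop-surface}
The class $2K_f-(s-2)F$ is represented by a closed oriented surface $\Sigma$ such that every connected component $\Sigma_0$ satisfies $d:=\Sigma_0\cdot F\geq0$ and
\begin{equation}\label{eq-key}
3K_f\cdot\Sigma_0=(s-4)d+\chi(\Sigma_0).
\end{equation}
\end{proposition}

\subsection{A section of $V^{\otimes2}$}
Let $v_0,\dots,v_{s-1}$ be the critical values. Triangulate the sphere as the double of an $s$-gon divided by the diagonals from one vertex. Take $v_0$ as this vertex, and regular values $u_1,\dots,u_{s-1}$ as the others.

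For each $i\geq1$, open up one edge $v_0u_i$ to a bigon. We can position the graph so that this bigon contains $v_i$. Inside it, add a loop at $u_i$ around $v_i$ and an edge from $u_i$ to $v_i$. The bigon now consists of two \emph{special} faces, with corners $v_0,u_i,u_i$ and $v_i,u_i,u_i$. Altogether there are
$$M=(2s-4)+2(s-1)=4s-6$$
triangular faces and $3M/2$ edges. Orient the edges arbitrarily.

Thicken the vertices to discs and the edges to bands. Let $R$ be their union. From now on a face $\Delta$ means one of the $M$ complementary closed discs.

\smallskip
\emph{The laminations.} On a fiber near $v_i$, choose a lamination $\Lambda_i$ containing the geodesic representatives of the vanishing cycles. The local monodromy $T_i$ preserves $\Lambda_i$ and each of its $N$ triangles in $F$. So $\Lambda_i$ is defined over the whole punctured disc at $v_i$. Over the discs at the $u_i$, choose minimal laminations $\calg_i$ in distinct orbits of the mapping class group. By parallel transport, the corners of each face give a triple of laminations, ordered by the boundary orientation.

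Fix $i\geq1$, and transport the data of the two special faces to a fiber over their common loop. The two ends of the loop give laminations of the form $\calg$ and $T_i\calg$. The remaining corners give $\Lambda_i$ and a transport $\Lambda_0'$ of $\Lambda_0$. The two faces induce opposite orientations on the loop. So, up to reversing both orders, their triples are
$$(\Lambda_i,\calg,T_i\calg)\qquad\text{and}\qquad(\Lambda_0',T_i\calg,\calg).$$
Change $\calg_i$ within its orbit so as to replace $\calg$ by $T_i^n\calg$, with $n$ large. By Lemma \ref{lem-twist}, one of the two triples is now positive and the other is negative. Moreover, the laminations at the two ends of every edge are transverse.

\smallskip
\emph{The metrics and centers.} Let $D_i$ be a small disc about $v_i$, inside the vertex disc. In the standard model, $f^{-1}(D_i)$ consists of a piece
$$\{|x|\leq1,\ |y|\leq1,\ xy\in D_i\}$$
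for each node, and of the product of $D_i$ with the complement in $F$ of annuli around the vanishing cycles. We place these annuli in thin collars of the corresponding closed geodesics. Over $\partial D_i$, take the hyperbolic metrics given by the Fenchel--Nielsen twist realizing $T_i$. The surface cut along those geodesics is then constant, and we choose constant centers on it.

Trivialize $f$ over each face, and choose there a constant hyperbolic metric and adapted centers. Over each band, choose metrics which are constant in the direction of the edge and interpolate between the two adjacent faces. Interpolate the centers of its two laminations too, keeping each center in its hexagon. Finally, extend the metrics and centers over the vertex discs, with the $D_i$ removed. All this is possible because the space of hyperbolic metrics, the hexagons and the triangles are contractible. Fix $r$ so large that Lemma \ref{lem-cross} applies on every band.

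\smallskip
\emph{The section.} Over each vertex disc, outside the $D_i$, take the line field of its lamination. Over each band, take a counterclockwise passage in the direction of the oriented edge.

Over $\partial D_i$, the field is constant outside the collars and tangent to their core geodesics. After a small homotopy, it is tangent to the concentric circles of the collars. It therefore extends over $D_i$: constantly on the product part, and by the direction of $\sqrt{-1}\,(x\partial_x-y\partial_y)$ on the nodal pieces. Since $H^1(S^3,\mathbb Z)=0$, we can modify this unit section of $V^{\otimes2}$ near each critical point so that it extends there too.

Multiply it by a non-negative function which vanishes exactly at the singular points of the line field. We obtain a continuous section $\xi$ of $V^{\otimes2}$ over $f^{-1}(R)$. Its zero set $Z$ is an unramified cover of $R$ of degree $N$, and $\xi$ has fiberwise index $-1$ along $Z$.

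\subsection{Proof of Proposition \ref{prop-surface}}
Over the boundary of a face $\Delta$, the section $\xi$ is a loop as in Proposition \ref{prop-triple}. Let $\Gamma_\Delta$, $W_\Delta$ and $k_\Delta$ be its data. Its winding function is
$$c_\Delta=a_\Delta+\mathbf 1_{W_\Delta},\qquad a_\Delta=1-k_\Delta .$$
On the $s-1$ negative special faces we have $W_\Delta=F$. For these faces only, we redefine $W_\Delta=\emptyset$ and $a_\Delta=2-k_\Delta$; this leaves $c_\Delta$ unchanged. The face boundaries traverse each edge once in each direction, so $\sum k_\Delta=3M/2$. Therefore
\begin{equation}\label{eq-sum}
\sum_\Delta a_\Delta=M-\frac{3M}{2}+(s-1)=2-s.
\end{equation}

\emph{The class of the zero locus.} Identify $\Delta$ with the unit disc, and extend $\xi$ over $F\times\Delta$ by
$$\xi(x,tz)=t\,\xi(x,z),\qquad |z|=1,\quad 0\leq t\leq1.$$
The new zeros are the fiber $F\times\{0\}$ and the radial extension of $\partial Z$. The fiber has multiplicity $c_\Delta(x)$ at $x\notin\Gamma_\Delta$. The radial extension consists of a disc $\{p\}\times\Delta$ for each isolated point $p$ of $\Gamma_\Delta$, and an annulus ending on $\gamma\times\{0\}$ for each curve $\gamma$.

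Let $Z'$ be the union of $Z$ with all these discs and annuli, oriented by the base. It has multiplicity $-1$, so
$$-2K_f=\Big[-Z'+\sum_\Delta\big(a_\Delta F+W_\Delta\big)\Big].$$
The oriented boundary of $Z'$ is $-\sum\gamma=\sum\partial W_\Delta$. Hence $Z'$ and the surfaces $W_\Delta\times\{0\}$, the latter with reversed orientation, glue to a closed oriented surface. By \eqref{eq-sum}, its class is $2K_f-(s-2)F$.

This surface has a transverse double point $(p,0)$ for each isolated point $p$ of $\Gamma_\Delta$ lying in $W_\Delta$. At each double point, replace the two small discs by an annulus, compatibly with the orientations. The result is $\Sigma$.

\smallskip
\emph{The Euler characteristic.} Fix a component $\Sigma_0$. Its part $Z_0$ over $R$ is a cover of degree $d=\Sigma_0\cdot F\geq0$. For a given face $\Delta$, let $W_0$ be the union of the components of $W_\Delta$ belonging to $\Sigma_0$. Let $n$ be the number of sheets of $Z_0$ over $\partial\Delta$ which move along curves, and $m$ the number of isolated points of $\Gamma_\Delta$ in $W_0$.

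By construction, the curves in question are exactly those of $\partial W_0$. The other $d-n$ sheets are capped by discs, and exactly $m$ of these discs meet $W_\Delta$. Put
$$b_\Delta=n+2m-\chi(W_0).$$
Since $\chi(R)=2-M$, we get
\begin{equation}\label{eq-euler}
\chi(\Sigma_0)=d(2-M)+\sum_\Delta\big(d-n+\chi(W_0)-2m\big)=2d-\sum_\Delta b_\Delta .
\end{equation}

\emph{The degree of $V^{\otimes3}$.} On a small vertical circle about a point of $Z$, the section $\xi/|\xi|$ has degree $-1$. The space of such circle maps retracts canonically onto the maps $u\mapsto\alpha u^{-1}$, where $u\in V$ and $\alpha\in V^{\otimes3}$ are unit vectors. This defines a trivialization $\alpha$ of $V^{\otimes3}$ along $Z$. In any trivialization of $V$ along a loop in $Z$, the winding number of $\alpha$ equals that of $\xi$ along a push-off of the loop in a constant vertical direction.

The number $-3K_f\cdot\Sigma_0$ is the total index of an extension of $\alpha$ from $Z_0$ to the remaining pieces. We may compute it before resolving the double points. Fix a face, and write $a=a_\Delta$.

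A disc $\{p\}\times\Delta$ contributes the value of $c_\Delta$ near $p$. So the discs contribute
\begin{equation}\label{eq-discs}
(d-n)a+m.
\end{equation}

Let $\gamma\subset\partial W_0$ be a curve carrying $n_\gamma$ sheets. During one turn around $\partial\Delta$, each singular point on $\gamma$ advances by three segments, to the position of the next one. So the corresponding boundary circle of $Z_0$ runs once around $\gamma$ and $n_\gamma$ times around $\partial\Delta$.

Trivialize $V$ along $\gamma$ by the tangent direction, after rounding the corners. Push the circle to the right. It then lies on a torus $\gamma'\times\partial\Delta$, where $\gamma'$ is a parallel curve inside $W_0$, and $\xi$ has no zero on this torus. Let $w_\gamma$ be the winding number of $\xi$ along $\gamma'$ at a fixed time, in this trivialization. The winding number of $\xi$ in the direction of $\partial\Delta$ is $a+1$. Hence that of $\alpha$ along $\gamma$ is
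$$w_\gamma+n_\gamma(a+1).$$

Recall that the curves $\gamma$ are oriented opposite to $\partial W_0$. Apply the Poincar\'e--Hopf formula to $\xi$, at a fixed time, on the slightly smaller surface bounded by the $\gamma'$. It gives
$$-m=2\chi(W_0)-\sum_\gamma w_\gamma .$$
By the same formula, an extension of $\alpha$ over $W_0$ has total index
$$3\chi(W_0)-\sum_\gamma\big(w_\gamma+n_\gamma(a+1)\big)=\chi(W_0)-m-n(a+1).$$
This enters with the opposite sign, because $W_0$ has the reversed orientation in $\Sigma_0$. Adding \eqref{eq-discs}, we find that the face contributes $da_\Delta+b_\Delta$. By \eqref{eq-sum} and \eqref{eq-euler},
$$-3K_f\cdot\Sigma_0=(2-s)d+2d-\chi(\Sigma_0),$$
which is \eqref{eq-key}. \qed

\subsection{Proof of Theorem \ref{thm-ineq}}\label{sec-ex}
Put $q=\lfloor(s-2)/3\rfloor$, so that $s-4\leq3q$. A closed connected oriented surface has Euler characteristic at most $2$. Hence \eqref{eq-key} gives $K_f\cdot\Sigma_0\leq qd+\frac23$. The left side is an integer, so $K_f\cdot\Sigma_0\leq qd$. The degrees $d$ add up to $4g-4$. Summing over the components, we obtain
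$$2K_f^2-(s-2)(2g-2)=K_f\cdot\Sigma\leq q(4g-4),$$
which is \eqref{eq-main}.

For equality we use a construction of the type introduced by Beauville \cite{bea}; see also \cite{ttz}. Let $B_1$ be the set of $n$-th roots of unity, and let $B_2\subseteq B_1$ have at least three elements. Let $\varphi_i:\,C_i\to\bbp^1$ be the connected $(\mathbb Z/2)^{|B_i|-1}$-cover branched over $B_i$. All its ramification indices are $2$.

The pencil $\varphi_1/\varphi_2$ on $C_1\times C_2$ has $2\deg\varphi_1\deg\varphi_2$ transverse base points. Blowing them up gives a fibration $f:\,S\to\bbp^1$. Its fibers are connected, since the members of the pencil are ample. The singular fibers lie over $B_1\cup\{0,\infty\}$ and are nodal. They have ample dualizing sheaves by adjunction. So $f$ is semi-stable, with $g\geq2$ and $s=n+2$.

Take $B_2=B_1$, and put $D=2^{n-1}$. Then $2g(C_i)-2=D(n-4)/2$, whence
$$2g-2=D^2(n-2),\qquad K_S^2=\tfrac12D^2(n-4)^2-2D^2 .$$
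It follows that
$$K_f^2=K_S^2+8(g-1)=\tfrac12D^2(n^2-4)=s(g-1).$$
For $n=3,4,5$, this is equality in \eqref{eq-main} with $s=5,6,7$.

Finally, apply the base change $t\mapsto t^k$ to the example with $s=5$, and resolve the singularities. This multiplies both $K_f^2$ and $s-2$ by $k$. We get equality for $s=3k+2$. \qed

\section{Symplectic Kodaira dimension}\label{sec-kod}

In this section we bound $K_f^2$ from below, and compare the result with Theorem \ref{thm-ineq}.

\subsection{Preliminaries}
A small perturbation of $f$ puts the critical points in distinct fibers, and changes neither $S$ nor the classes $F$ and $K_f$. We assume this done in the present subsection. Gompf's form $\omega$ \cite[Theorem 10.2.18]{gs} is symplectic on the fibers, and can be taken K\"ahler near the critical points. So there is a compatible almost complex structure $J$ for which all fibers are $J$-holomorphic.

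Blow down a maximal set of disjoint symplectic $(-1)$-spheres $E_1,\dots,E_\nu$, and write
$$K_S=K_0+E_1+\cdots+E_\nu ,$$
where $K_0$ is the pull-back of the canonical class of the minimal model. By definition, $\kappa(S)=-\infty$ if one of $K_0\cdot[\omega]$ and $K_0^2$ is negative. Otherwise $\kappa(S)$ is $0$ if both vanish, $1$ if only the first is positive, and $2$ if both are positive. It depends only on the oriented smooth manifold $S$ \cite{li06}.

Call a class \emph{effective} if it is a sum of classes of $J$-holomorphic curves, the empty sum being allowed. We use two known results.
\begin{itemize}
\item Each $E_i$ is effective, by \cite{mcd} and Gromov compactness.
\item If $b^+(S)>1$, then $K_0$ is effective. This is Taubes' theorem \cite{tau}, combined with the blow-up formula for the Seiberg--Witten invariants.
\end{itemize}

The next lemma is essentially known; see \cite{li00,sato,bh}, and \cite{ttz} for algebraic surfaces. We include a proof.

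\begin{lemma}\label{lem-lower}
Suppose that $\kappa(S)\geq0$. Then $E_i\cdot F\geq1$ for all $i$, and $K_0\cdot F\geq0$, with equality only if $K_0$ is torsion. Moreover,
\begin{equation}\label{eq-lower}
K_f^2=6(g-1)+K_0^2+K_0\cdot F+\sum_{i=1}^\nu(E_i\cdot F-1).
\end{equation}
\end{lemma}

\begin{proof}
By positivity of intersections, an effective class $A$ has $A\cdot F\geq0$, with equality only if its curves lie in fibers. By semi-stability and adjunction, $K_S$ is non-negative on every component of a fiber. Since $K_S\cdot E_i=-1$, we get $E_i\cdot F\geq1$.

We claim that $K_0\cdot F\geq0$, with equality only if $K_0=\lambda F$ in real cohomology for some $\lambda$. If $b^+(S)=1$, this is the light cone lemma, since both classes have non-negative square and pair non-negatively with $[\omega]$. If $b^+(S)>1$, then $K_0$ is effective, which gives the inequality. In case of equality $K_0$ is supported in fibers. As $K_0^2\geq0$, Zariski's lemma shows that it is a multiple of $F$. This proves the claim.

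If $K_0=\lambda F$, then $0=K_0^2=K_S\cdot K_0=\lambda(2g-2)$, so $K_0$ is torsion. Finally, \eqref{eq-lower} follows from
$$K_f^2=K_0^2-\nu+8(g-1),\qquad 2g-2=K_0\cdot F+\sum_{i=1}^\nu E_i\cdot F .$$
\end{proof}

\subsection{Proof of Theorems \ref{thm-main} and \ref{thm-six}}
We return to the original fibration, and suppose that $\kappa(S)\geq0$. All terms on the right of \eqref{eq-lower} are non-negative, so $K_f^2\geq6(g-1)$. If $s\leq5$, then Theorem \ref{thm-ineq} gives $K_f^2\leq5(g-1)$, a contradiction. Hence $s\geq6$.

If $s=6$, then Theorem \ref{thm-ineq} gives $K_f^2\leq6(g-1)$. So equality holds, $K_0\cdot F=0$, and $E_i\cdot F=1$ for every $i$. Consequently $\nu=2g-2$ and $K_0$ is torsion. This proves Theorem \ref{thm-six}. It also shows that $\kappa(S)=0$, so $\kappa(S)>0$ forces $s\geq7$.

For sharpness, use the examples of Section \ref{sec-ex}. The curve $C_i$ has genus $1$ if $|B_i|=4$, and genus $5$ if $|B_i|=5$. Thus $(|B_1|,|B_2|)=(4,4)$, $(5,4)$ and $(5,5)$ give $(\kappa(S),s)=(0,6)$, $(1,7)$ and $(2,7)$ respectively. \qed

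\begin{remark}
For $\kappa(S)\geq0$ and any $s$, combining \eqref{eq-main} with \eqref{eq-lower} yields
$$K_0^2+K_0\cdot F\leq(g-1)\Big(s-8+2\Big\lfloor\frac{s-2}{3}\Big\rfloor\Big).$$
For $s\geq6$ the right side is at most $2(s-6)(g-1)$. So this strengthens the bound $K_0^2\leq2(s-6)(g-1)$, obtained at the end of \cite{ltz} for algebraic surfaces of general type. For $s=7$ it reads $K_0^2+K_0\cdot F\leq g-1$, and the example of general type above gives equality.
\end{remark}

\end{document}
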